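# Every circular proof in linear logic with fixed points can be made finite

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the circular and the finitary proof systems for linear logic with least and greatest fixed points prove the same sequents. This answers the Brotherston–Simpson question for μMALL and μLL. The result also holds at the level of proofs. The equations described by a valid circular proof have exactly one solution in every categorical model, and one finitary proof denotes that solution in all models. The same is true of the intuitionistic calculus μLJ, at all types. There is no restriction on cuts, on the alternation of fixed points, or on the way threads split.

## 1. Introduction

Linear logic with fixed points is called μLL, and its exponential-free fragment μMALL. Each has two standard systems of finitely presented proofs. A *finitary* proof uses Park's rule with an explicit invariant [2, 11]. A *circular* proof only unfolds fixed points, but it may contain cycles, subject to a global condition on threads [3]. The regular parsimonious proofs of Acclavio, Curzi and Guerrieri [1] are circular proofs about one particular fixed point, that of streams. In [1] they are matched with finitary proofs under further restrictions.

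Every finitary proof can be turned into a circular one [10, 12]. The converse is the analogue of a conjecture of Brotherston and Simpson [7], and has remained open [9, 10, 16]. The corresponding statement for first-order inductive definitions is false [6].

**Previous results.**

- For the purely additive fragment, with one formula on each side of a sequent, Santocanale [18] and Fortier and Santocanale [13] proved that circular proofs have unique solutions in every μ-bicomplete category.
- With multiplicatives, finitisation was known under stronger validity conditions. See Doumane [10], Nollet, Saurin and Tasson [16], and, with preservation of denotations for *strongly valid* proofs, Ehrhard, Jafarrahmani and Saurin [12]. Strong validity requires a witnessing thread that eventually uses the same formula occurrence whenever it revisits a node.
- Curzi and Das [8] proved, by way of second-order arithmetic, that circular and finitary μLJ represent the same first-order functions on the natural numbers.
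- Translations of unrestricted cyclic proofs are known when the target has quantifiers and can reason about numbers or well-founded orders [5, 19, 20], most recently in the abstract setting of Grotenhuis and Otten [14]. These means are not available in μMALL.

**New results.**

**Theorem 1.** *A sequent of μMALL, or of μLL, has a circular proof if and only if it has a finitary proof.*

A circular proof can be read as a finite system of equations between morphisms, with one equation for each inference.

**Theorem 2.** *Let π be a circular proof of μMALL, μLL or μLJ.*

1. *In every categorical model of the logic, the equations of π have exactly one solution.*
2. *There is a finitary proof of the same sequent, in the same logic, which in every model denotes the value of that solution at the root of π.*

Models are only required to have initial algebras and final coalgebras of definable functors. No completeness or order enrichment is assumed, so ordinal approximants are not available.

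**The idea.** The difficulty is that threads split. Consider a function $g$ on pairs of binary trees such that $g(\mathrm{node}(x_1,x_2),y)$ may call $g(x_1,x_2)$, $g(y,x_1)$ or $g(y,x_2)$. An induction on one argument needs a hypothesis about the other, but the other may itself descend from the first.

For each subset $S$ of a sequent we construct a new fixed-point formula. It describes how the descendants of $S$ interact with the rest of the proof, and its pattern of μ and ν comes from a deterministic parity automaton. These formulas supply the induction invariants. Once the descendants of an occurrence are packed into one such formula, their thread no longer splits.

The formulas are interpolants in the style of Maehara; proof-relevant interpolation for strongly valid circular proofs is studied in [17]. The use of an automaton-derived formula as an induction invariant is inspired by Walukiewicz's completeness proof for the modal μ-calculus [22]. The reading of proofs as equations is Santocanale's [18].

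## 2. Proofs and models

Formulas are built from literals, units and fixed-point variables by ⊗, ⅋, &, ⊕, $\mu X$ and $\nu X$, and for μLL also by ! and ?. Fixed-point variables occur only positively. Sequents are one-sided lists of closed formulas. Both systems contain the usual rules of linear logic, including cut. The finitary system adds

$$\frac{\vdash\Gamma,A[\mu X.A/X]}{\vdash\Gamma,\mu X.A}\qquad\qquad\frac{\vdash\Gamma,B\qquad\vdash B^\perp,A[B/X]}{\vdash\Gamma,\nu X.A}.$$

The circular system instead has the first rule, *unfolding*, for both μ and ν.

A *circular pre-proof* is a finite rooted graph in which every node is reachable from the root. Each node carries a sequent and a rule instance with that conclusion. For each premise it has an edge to a node carrying that premise, up to a specified permutation. Every formula occurrence in a premise, except a cut formula, is the *child* of exactly one occurrence in the conclusion.

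A *thread* on an infinite path follows the child relation from some point on. It is *valid* if it is unfolded infinitely often and the smallest formula unfolded infinitely often, in the subformula order, is a ν-formula. A *circular proof* is a pre-proof in which every infinite path has a valid thread.

A *model* of μMALL is a ∗-autonomous category $\mathcal C$ with finite products, together with a class $\mathfrak F$ of functors $\mathcal C^n\to\mathcal C$ such that:

- $\mathfrak F$ contains the projections, the constant functors, ⊗ and &;
- $\mathfrak F$ is closed under composition and under the duality $F^\perp(X)=F(X^\perp)^\perp$;
- if $F\in\mathfrak F$, then every $F(X,-)$ has an initial algebra, and the resulting functor of $X$ is in $\mathfrak F$.

Final coalgebras exist by duality. A model of μLL also has a linear exponential comonad $!\in\mathfrak F$. This is the notion of [11], without the requirement of strengths.

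We suppress canonical isomorphisms and index tensor products by finite sets. A proof of $\vdash A_1,\dots,A_j$ denotes a morphism $A_1^\perp\otimes\dots\otimes A_j^\perp\to\bot$. Each rule induces its usual operation on morphisms, and unfolding is composition with the structure isomorphism of the fixed point. A *solution* of a pre-proof assigns a morphism to every node, so that each is obtained from those of its premises by the operation of its rule.

Closed formulas, preordered by finitary provability of $A\multimap B$, form a model. A reader interested only in Theorem 1 may take $\mathcal C$ to be this preorder. All equations between parallel morphisms are then automatic, and Lemma 6 and §5.5 can be skipped.

## 3. Schemes

Fix a model. We introduce an abstract form of circular proof that is closed under the constructions we need. Formulas now stand on the left, so the good threads are μ-threads.

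### 3.1 Graphs

A *graph* is a finite directed multigraph. We write $E_v$ for the set of edges leaving $v$, and $ve$ for the target of $e\in E_v$. A node is a *leaf* if $E_v=\emptyset$, and *inner* otherwise.

A *map* $p:G'\to G$ is a function on nodes together with, for each inner node $x$, an identification $E_x=E_{p(x)}$ such that $p(xe)=p(x)e$. Leaves may be sent anywhere. A *cover* is a surjective map that sends leaves to leaves.

Consider a system of equations on $G$ that prescribes $g_v$ at each leaf and gives $g_v$ as a function of $(g_{ve})_{e\in E_v}$ at each inner node. Such a system pulls back along a cover.

**Lemma 3.** *Let $G'\to G$ be a cover. If the pulled-back systems on $G'$ and on $G'\times_G G'$ have unique solutions, so does the system on $G$.*

*Proof.* Distinct solutions on $G$ pull back to distinct solutions on $G'$. Conversely, the solution on $G'$ pulls back along the two projections to two solutions on $G'\times_GG'$. These agree, so the solution is constant on fibres and descends to $G$. ∎

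### 3.2 Hierarchies

A *hierarchy* of height $n$ is a list $H=(\eta_i,F_i)_{1\le i\le n}$ with $\eta_i\in\{\mu,\nu\}$ and $F_i:\mathcal C^n\to\mathcal C$ in $\mathfrak F$. It represents the equations $X_i=F_i(X)$, with $X_n$ outermost.

Its *value* is a tuple $\rho\in\mathcal C^n$ with isomorphisms $u_i:\rho_i\to F_i(\rho)$. The value is defined by recursion on $n$, functorially in any further parameters. Let $H[Z]$ be the hierarchy of the first $n-1$ equations with $X_n:=Z$. Let $\rho^Z$ be its value followed by $Z$. Put

$$\Phi(Z)=F_n(\rho^Z),\qquad M=\eta_nZ.\Phi(Z),\qquad\rho=\rho^M.$$

The map $u_n:M\to\Phi(M)$ is the unfolding of this fixed point. For $i<n$, the map $u_i$ is the component at $M$ of the isomorphism $\rho_i^Z\to F_i(\rho^Z)$, which is natural in $Z$.

The *dual* hierarchy exchanges μ and ν and replaces each $F_i$ by $F_i^\perp$. Its value is $\rho^\perp$, with isomorphisms $(u_i^{-1})^\perp$.

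### 3.3 Tracks

A *modality* on a finite set $O$, of finite arity $E$, consists of functors $T_S:\mathcal C^E\to\mathcal C$ in $\mathfrak F$, one for each nonempty $S\subseteq O$, and natural maps

$$m:T_S(Y)\otimes T_{S'}(Y')\to T_{S\cup S'}(Y\otimes Y')\qquad(S\cap S'=\emptyset)$$

that are associative and compatible with the symmetry. The tensor $Y\otimes Y'$ is taken componentwise. We also write $m$ for iterates of these maps. A factor $T_S(Y)$ with $S=\emptyset$ is always omitted, and its argument $Y$ is taken to be $1$. We abbreviate $T_{\{a\}}$ to $T_a$, and $T_S((Y_e)_{e\in E})$ to $T_S(Y_e)$.

A *track* on a graph $G$ consists of the following data.

1. A hierarchy $H$, of height $n$ and with value $\rho$.
2. For each node $v$, a finite set $O_v$ of *occurrences*. Each occurrence $a$ has a functor $A_a:\mathcal C^n\to\mathcal C$ in $\mathfrak F$. Put $|S|=\bigotimes_{a\in S}A_a(\rho)$.
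3. For each $e\in E_v$, pairwise disjoint sets of *children* $ae\subseteq O_{ve}$, for $a\in O_v$. Put $Se=\bigcup_{a\in S}ae$. The elements of $N_e=O_{ve}\setminus O_ve$ are called *new* on $e$.
4. For each inner node $v$, a modality on $O_v$ of arity $E_v$.
5. For each occurrence $a$ at an inner node, a *level* $\lambda(a)\in\{0,\dots,n\}$ and a natural transformation
$$\theta_a(X):A'_a(X)\to T_a\Big(\bigotimes_{b\in ae}A_b(X)\Big).$$
If $\lambda(a)=0$, then $A'_a=A_a$. If $\lambda(a)=i>0$, we require $A_a(X)=X_i$, and $A'_a=F_i$.

Level $i>0$ thus means that $X_i$ is unfolded. Define $d_a=\theta_a(\rho)$ at level $0$, and $d_a=\theta_a(\rho)\circ u_i$ at level $i>0$. For nonempty $S\subseteq O_v$ put

$$d_S=m\circ\bigotimes_{a\in S}d_a\;:\;|S|\to T_S(|Se|).$$

By associativity, every partition of $S$ into sets $S_j$ satisfies

$$d_S=m\circ\bigotimes_jd_{S_j}.\tag{1}$$

A *thread* on an infinite path $e_0e_1\dots$ is a sequence of occurrences $(a_i)_{i\ge i_0}$ with $a_{i+1}\in a_ie_i$. It is *good* if $j=\limsup_i\lambda(a_i)$ is positive and $\eta_j=\mu$.

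The *rank* of a track of height $n$ is the lexicographically least triple among the following:

- $(k,n,0)$, where every inner node has at most $k$ occurrences, and each $N_e$ is either empty or all of $O_{ve}$;
- $(k,n,1)$, where every occurrence has at most $k$ descendants at the end of any finite path that ends at an inner node.

We use two constructions on tracks.

**Restriction.** Let $p:G'\to G$ be a map. Let $O'_x\subseteq O_{p(x)}$ be subsets closed under children, that is, $O'_xe\subseteq O'_{xe}$. They inherit the structure of a track on $G'$. When $O'_x=O_{p(x)}$ for all $x$, we call this the *pullback*. Pullback does not increase rank.

**Truncation.** Let the track $c$ have height $n\ge1$. Call an occurrence *top* if its level is $n$. Write $S^+$ for the top elements of $S$ and $S^-$ for the others.

Put $|S|_Z=\bigotimes_{a\in S}A_a(\rho^Z)$. This is a functor of $Z$, and $|S|_M=|S|$. Its action on a morphism $h$ is written $|S|_h$. The track provides maps, natural in $Z$,

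$$d_a^Z:|a|_Z\to T_a(|ae|_Z)\quad(a\text{ not top}),\qquad\theta^Z_a:\Phi(Z)\to T_a(|ae|_Z)\quad(a\text{ top}).$$

In the first case $d_a=d_a^M$. In the second, $|a|_Z=Z$ and $d_a=\theta_a^M\circ u_n$.

Suppose we are given an object $Z$ and, for each top $a$, objects $W_{a,e}$ and a map $z_a:Z\to T_a(W_{a,e})$. The *truncation* $c[Z,z]$ is the track with hierarchy $H[Z]$, the same occurrences, functors $A_a(-,Z)$, and modalities

$$T'_S(Y)=T_S\Big(Y_e\otimes\bigotimes_{a\in S^+}W_{a,e}\Big).$$

Occurrences that are not top keep their levels, children and transformations. A top occurrence gets level $0$, no children, and $\theta_a=z_a$. A good thread of $c$ that contains no top occurrence is a good thread of $c[Z,z]$.

### 3.4 Schemes

A *scheme* consists of a graph, a finite family of tracks on it, indexed by $c$, and the following data:

- for each node $v$, an object $K_v$;
- for each leaf $v$, a morphism $\ell_v:\bigotimes_c|O_v^c|\to K_v$;
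- for each inner node $v$, a *rule*, which is a function natural in the $Y^c\in\mathcal C^{E_v}$:

$$R_v:\prod_{e\in E_v}\mathcal C\Big(\bigotimes_c(Y_e^c\otimes|N_e^c|),\,K_{ve}\Big)\to\mathcal C\Big(\bigotimes_cT^c_{O^c_v}(Y^c),\,K_v\Big).$$

A *solution* is a family $g_v:\bigotimes_c|O^c_v|\to K_v$ that equals $\ell_v$ at leaves and satisfies

$$g_v=R_v\big((g_{ve})_e\big)\circ\bigotimes_cd^c_{O^c_v}$$

at inner nodes. Here $R_v$ is taken at $Y_e^c=|O^c_ve|$. The scheme is *valid* if every infinite path has a good thread in some track.

**Theorem 4.** *Every valid scheme has exactly one solution.*

## 4. Proof of Theorem 4: reductions

We use induction on the multiset of the ranks of the tracks, in the well-founded multiset order. Replacing one rank by finitely many smaller ranks decreases this multiset. Let $P$ be a valid scheme on $G$.

### 4.1 Separating families of descendants

Suppose some track $c$ has rank $(k,n,1)$. Take a set of $\max_v\#O_v^c$ colours, and consider pairs $(v,\kappa)$ where $\kappa$ is a colouring of $O_v^c$. Along an edge, children inherit the colour of their parent. New occurrences receive, by a fixed choice, distinct colours that no child has inherited. The pairs reachable from injective colourings form a cover $G'$ of $G$.

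Pull $P$ back to $G'$, and replace $c$ by its restrictions to the individual colours. Precompose each rule with the map $m$ for the partition into colours. By (1), the equations are the pullbacks of those of $P$. Threads keep their colour, so the new scheme is valid.

Each nonempty colour class is the set of descendants of one occurrence along some path. At an inner node it therefore has at most $k$ elements. On each edge, a class is either entirely inherited or a single new occurrence. So the new tracks have rank at most $(k,n,0)$.

The induction hypothesis applies to this scheme and to its pullback to $G'\times_GG'$. Lemma 3 finishes this case.

### 4.2 One component and one track

We may now assume that every rank ends in $0$. We solve the equations one strongly connected component of inner nodes at a time, treating a component after all those it can reach. It suffices to prove unique solvability on a component $D$ for arbitrary values at the targets of the edges leaving $D$.

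If $D$ has no internal edge, its equation is an explicit definition. Otherwise, choose an infinite path in $D$ that uses every internal edge infinitely often. It has a good thread in some track $c$. Let $(k,n,0)$ be the rank of $c$; then $k,n\ge1$. The thread crosses every internal edge. Hence $c$ has an occurrence at every node of $D$, and by the rank condition it has no new occurrence on any internal edge.

Pull the scheme back to the graph consisting of $D$ and one fresh leaf for each edge leaving $D$. At such a leaf, remove the new occurrences of $c$ by currying: replace $K$ by $|N_e^c|\multimap K$.

From now on $P$ and $G$ denote this scheme and its graph. Notation without a track index refers to $c$. We have arranged that

> $c$ has no new occurrences, and $O_v\neq\emptyset$ at every inner node $v$.

Call a track *small* if its rank is less than $(k,n,0)$. The induction hypothesis gives:

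> **(IH)** A valid scheme has a unique solution if its tracks consist of small tracks and at most one pullback of each track of $P$ other than $c$.

### 4.3 The case $\eta_n=\nu$

Replace $c$ by the truncation $c[M,d]$, where $W_{a,e}=|ae|$ and $z_a=d_a$. The children of top occurrences are now new. Use the old rules with $Y_e\otimes|O_v^+e|$ in place of $Y_e$. The equations do not change.

A good thread of $c$ contains only finitely many top occurrences, so a suffix of it is good in the truncation. The truncation has rank at most $(k,n-1,1)$. Thus (IH) applies.

## 5. Proof of Theorem 4: the case $\eta_n=\mu$

Now $M$ is the initial Φ-algebra, with structure map $\mathrm{in}=u_n^{-1}$.

### 5.1 Interpolants

We first move the other tracks to the right. Put

$$I_v=\Big(\bigotimes_{c'\ne c}|O_v^{c'}|\Big)\multimap K_v,$$

and regard $g_v$ and $\ell_v$ as maps $|O_v|\to I_v$. The rule $R_v$, precomposed with the maps $d^{c'}$ of the other tracks, gives a function

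$$\prod_e\mathcal C(Y_e,I_{ve})\to\mathcal C(T_{O_v}(Y),I_v)$$

natural in $Y$. By the Yoneda lemma it has the form $(f_e)\mapsto\beta_v\circ T_{O_v}(f_e)$ for a map $\beta_v:T_{O_v}(I_{ve})\to I_v$. The equations of $P$ become $g_v=\beta_v\circ T_{O_v}(g_{ve})\circ d_{O_v}$.

We extend these equations to subsets. Call a pair $(v,S)$ with $S\subseteq O_v$

- *full* if $S=O_v\ne\emptyset$;
- *proper* if $v$ is inner and $\emptyset\ne S\ne O_v$;
- *terminal* otherwise.

An edge $e$ takes $(v,S)$ to $(ve,Se)$. An infinite path of pairs *carries a good thread* if some good thread of $c$ lies within its sets $S$.

The infinite paths of proper pairs that carry a good thread form an ω-regular language, since an automaton can guess the thread. Whether a path carries a good thread does not depend on any finite prefix. Every ω-regular language is recognised by a deterministic parity automaton [21].

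Take the product of such an automaton with the graph of proper pairs. Keep the part reachable from the nodes of the form (pair, initial state), and call its nodes *proper states*. Number them $1,\dots,s$ in order of nondecreasing priority. Put $\eta'_q=\mu$ if the priority of $q$ is accepting, and $\eta'_q=\nu$ otherwise. Then:

> **(∗)** An infinite path of proper states carries a good thread if and only if the largest state $q$ that it visits infinitely often has $\eta'_q=\mu$.

Let $Q$ be the graph with the following nodes, called *states*:

- the nodes $v$ of $G$, with their edges, called *outer* states and lying over $(v,O_v)$;
- the terminal pairs, as leaves;
- the proper states.

For a pair $(v,S)$, let $[v,S]$ be the outer state $v$ if the pair is full, the pair itself if it is terminal, and a chosen proper state over it otherwise. For $a\in O_v$, abbreviate $[ve,ae]$ to $[ae]$. If $q$ is a proper state over $(v,S)$, then $qe$ is its successor in the product when $(ve,Se)$ is proper, and is $[ve,Se]$ otherwise.

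Write $S_q$ for the set of occurrences of a state $q$, and $T_q$ for $T_{S_q}$. Always $S_{qe}=S_qe$.

We have defined $I_q$ for outer states. For terminal $q$ put $I_q=|S_q|$ and $\ell_q=\mathrm{id}$. For proper states, let $(I_q)$ be the value of the hierarchy

$$H'=\big(\eta'_q,\ T_q(X_{qe})\big)_{1\le q\le s},$$

in which $X_{qe}$ means the constant $I_{qe}$ when $qe$ is not proper. Let $\beta_q$ be the inverse of the unfolding of $I_q$.

Every inner state now has a map $\beta_q:T_q(I_{qe})\to I_q$. Consider the following equations for maps $g_q:|S_q|\to I_q$:

$$g_q=\ell_q\quad(q\text{ a leaf}),\qquad g_q=\beta_q\circ T_q(g_{qe})\circ d_{S_q}\quad(q\text{ inner}).\tag{2}$$

On outer states these are the equations of $P$.

### 5.2 Using the induction hypothesis

A *small coalgebra* consists of a map of graphs $G'\to Q$, written $x\mapsto q_x$, finitely many small tracks $j$ on $G'$, and natural maps

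$$\omega_x:\bigotimes_jT^j_{O_x^j}(Y^j)\to T_{q_x}\Big(\bigotimes_j(Y_e^j\otimes|N^j_e|)\Big)$$

at inner nodes. We require:

> **(V)** If the image in $Q$ of an infinite path carries a good thread, then the path has a good thread in one of the tracks $j$.

The *carriers* and *structure maps* of the coalgebra are

$$C_x=\bigotimes_j|O^j_x|,\qquad\delta_x=\omega_x\circ\bigotimes_jd^j_{O^j_x}:C_x\to T_{q_x}(C_{xe}).$$

Small coalgebras pull back along maps of graphs.

**Lemma 5.** *In a small coalgebra, any maps $f_x:C_x\to I_{q_x}$ given at the leaves extend uniquely to a family satisfying*

$$f_x=\beta_{q_x}\circ T_{q_x}(f_{xe})\circ\delta_x\tag{3}$$

*at all inner nodes.*

*Proof.* First consider the nodes over outer states. They are closed under edges, and they form a graph that maps to $G$. Equip it with the tracks $j$ and the pullbacks of the tracks of $P$ other than $c$. At a node over $v$, use $K_v$ and the rule $R_v$ precomposed with $\omega_x$. After currying, the equations of this scheme are (3). It is valid by (V) and the validity of $P$. So (IH) gives a unique solution on these nodes.

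Now turn these nodes into leaves, with the values just found. All remaining inner nodes lie over proper states. Add to the tracks $j$ one track whose hierarchy is the dual of $H'$. It has one occurrence at each node $x$, with functor $X_{q_x}$ if $q_x$ is proper and the constant $I_{q_x}^\perp$ otherwise. At an inner node this occurrence has level $q_x$, one child on each edge, modality $T_{q_x}^\perp$, and $\theta=\mathrm{id}$. Its map $d$ is $\beta_{q_x}^\perp$.

Proper states exist only if $k\ge2$. So the new track has rank at most $(k-1,s,0)$, and is small.

Take $K_x=\bot$. The rule at $x$ receives maps $Y_e\otimes Y'_e\to\bot$, where $Y'$ belongs to the new track and $Y_e$ collects the other factors. It transposes them to $f_e:Y_e\to(Y'_e)^\perp$ and returns the transpose of $T_{q_x}(f_e)\circ\omega_x$. The equations of this scheme are the transposes of (3).

The scheme is valid. If the image of an infinite path carries a good thread, use (V). If it does not, then by (∗) its largest recurring state has type ν in $H'$. That state has type μ in the dual hierarchy, so the thread of the new track is good. Now (IH) applies. ∎

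### 5.3 The invariant

The induction invariant is the finite product

$$J=M\ \&\ \prod_{a\text{ top}}T_a(I_{[ae]}),$$

where $a$ ranges over the top occurrences at all inner nodes of $G$. Its projections are $\mathrm{pr}_M$ and $\mathrm{pr}_a$.

We now run the scheme with $J$ in place of $M$. When a top occurrence $a$ is reached, we apply $\mathrm{pr}_a$ instead of unfolding it. From then on, all its descendants are represented by a single interpolant.

Formally, a *configuration* is a triple $x=(q,S,\mathbf p)$. Here $q$ is a state over some node $v$, the set $S\subseteq S_q$ consists of the *raw* occurrences, and $\mathbf p$ is a set of states over $v$, called *blocks*. The sets $S_p$ for $p\in\mathbf p$ must be nonempty and pairwise disjoint, with union $S_q\setminus S$. Put

$$C_x=|S|_J\otimes\bigotimes_{p\in\mathbf p}I_p.$$

There are finitely many configurations, of three kinds. For the first two we define a map $\varphi_x:C_x\to I_q$ directly.

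- **(a)** Some block is outer. Then $x=(v,\emptyset,\{v\})$. Put $\varphi_x=\mathrm{id}$.
- **(b)** No block is outer and $q$ is a leaf. Then all blocks are terminal. Put $\varphi_x=\ell_q\circ(|S|_{\mathrm{pr}_M}\otimes\mathrm{id})$.
- **(c)** No block is outer and $q$ is inner. Then all blocks are proper.

Make the configurations into a graph over $Q$ whose leaves are those of kinds (a) and (b). For $x$ of kind (c) put

$$xe=\big(qe,\ S^-e,\ \{pe:p\in\mathbf p\}\cup\{[ae]:a\in S^+\}\big).$$

We omit any block equal to $[ve,\emptyset]$, whose interpolant is $1$. Define

$$\delta_x=m\circ\Big(\bigotimes_{a\in S^-}d_a^J\otimes\bigotimes_{a\in S^+}\mathrm{pr}_a\otimes\bigotimes_{p\in\mathbf p}\beta_p^{-1}\Big):C_x\to T_q(C_{xe}).\tag{4}$$

These are the carriers and structure maps of a small coalgebra with $\omega=m$ and the following two tracks.

- The first is the truncation $c[J,\mathrm{pr}]$, restricted to the raw occurrences. Its rank is at most $(k,n-1,0)$.
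- The second has hierarchy $H'$, and its occurrences are the blocks. A block $p$ has functor $X_p$ if it is proper, and the constant $I_p$ otherwise. At an inner configuration it has level $p$, child $pe$ unless that is omitted, and $\theta_p=\mathrm{id}$. The modality of a set of blocks is that of $c$ at the union of their sets $S_p$. The blocks $[ae]$ are new. Each block has at most one descendant along a path, and proper blocks exist only if $k\ge2$. So the rank is at most $(k-1,s,1)$.

To check (V), take a good thread of $c$ carried by an infinite path of configurations. If it stays raw forever, it contains no top occurrence, and it is good in the first track. Otherwise it eventually lies within a sequence of blocks $p,pe,pee',\dots$, all of them proper. By (∗), that sequence is a good thread of the second track.

Lemma 5 now extends the leaf values to maps $\varphi_x:C_x\to I_q$ satisfying (3). In particular we obtain

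$$\psi_q:=\varphi_{(q,S_q,\emptyset)}:|S_q|_J\to I_q.$$

**Lemma 6.** *Let $x=(q,S,\mathbf p)$ and $y=(r,S',\mathbf p')$ be configurations with $r\in\mathbf p$. Put $x[y]=(q,\,S\cup S',\,(\mathbf p\setminus\{r\})\cup\mathbf p')$. Then*

$$\varphi_{x[y]}=\varphi_x\circ(\mathrm{id}\otimes\varphi_y).$$

*Proof.* Also allow the degenerate pairs $(x,y)$ with $x$ over $v$ and $y=([v,\emptyset],\emptyset,\emptyset)$. For these, $x[y]=x$ and $\varphi_y=\mathrm{id}_1$.

Make the pairs into a graph. A pair is inner when $r$ is proper, and then its successors are $(xe,ye)$. In that case $x$, $y$ and $x[y]$ all have kind (c), and $(xe)[ye]=(x[y])e$. So $(x,y)\mapsto x[y]$ is a map of graphs, and we may pull back the small coalgebra (4) along it. By Lemma 5, it suffices to show that the two sides agree at leaves and that both satisfy (3).

Agreement is clear for degenerate pairs. If $r$ is outer, then $\varphi_x=\mathrm{id}$ and $x[y]=y$. If $r$ is terminal with $S_r\ne\emptyset$, then $x$, $y$ and $x[y]$ have kind (b), and agreement follows from $\ell_r=\mathrm{id}$.

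The left side satisfies (3) by definition. For the right side, use $\beta_r^{-1}\circ\varphi_y=T_r(\varphi_{ye})\circ\delta_y$ and the naturality and associativity of $m$. They give

$$\delta_x\circ(\mathrm{id}\otimes\varphi_y)=T_q(\mathrm{id}\otimes\varphi_{ye})\circ\delta_{x[y]}.$$

Composing with $\beta_q\circ T_q(\varphi_{xe})$ yields (3). ∎

### 5.4 Existence

Define an algebra $\alpha:\Phi(J)\to J$ by

$$\mathrm{pr}_M\circ\alpha=\mathrm{in}\circ\Phi(\mathrm{pr}_M),\qquad\mathrm{pr}_a\circ\alpha=T_a(\psi_{[ae]})\circ\theta_a^J.$$

A map $h:M\to J$ satisfies $h\circ\mathrm{in}=\alpha\circ\Phi(h)$ if and only if

$$\mathrm{pr}_M\circ h=\mathrm{id},\qquad\mathrm{pr}_a\circ h=T_a\big(\psi_{[ae]}\circ|ae|_h\big)\circ d_a\quad\text{for every top }a.\tag{5}$$

For the first component this follows from initiality. For the others it follows from the naturality of $\theta_a^Z$ and from $d_a=\theta_a^M\circ\mathrm{in}^{-1}$. Hence **exactly one map $h$ satisfies (5)**.

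Put $g_q=\psi_q\circ|S_q|_h$. If $q$ is a leaf, then $g_q=\ell_q\circ|S_q|_{\mathrm{pr}_M\circ h}=\ell_q$.

If $q$ is inner, let $S=S_q$ and $x=(q,S,\emptyset)$. By (4), (5) and the naturality of $d_a^Z$ and $m$,

$$\delta_x\circ|S|_h=T_q\Big(\big(\mathrm{id}\otimes\bigotimes_{a\in S^+}\psi_{[ae]}\big)\circ|Se|_h\Big)\circ d_S.$$

Applying Lemma 6 once for each block of $xe$ gives

$$\varphi_{xe}\circ\big(\mathrm{id}\otimes\bigotimes_{a\in S^+}\psi_{[ae]}\big)=\psi_{qe}.$$

Therefore

$$g_q=\beta_q\circ T_q(\varphi_{xe})\circ\delta_x\circ|S|_h=\beta_q\circ T_q(g_{qe})\circ d_S.$$

So $g$ satisfies (2), and its restriction to the outer states solves $P$.

### 5.5 Uniqueness

Let $g$ be any solution of $P$. We first extend it to a solution of (2). Turn the outer states of $Q$ into leaves with values $g_v$, and restrict $c$ to the sets $S_q$. This track has no new occurrences, and it has at most $k-1$ occurrences at each remaining inner state. With $\omega=\mathrm{id}$ it is a small coalgebra, so Lemma 5 gives the extension.

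Define $h:M\to J$ by

$$\mathrm{pr}_M\circ h=\mathrm{id},\qquad\mathrm{pr}_a\circ h=T_a(g_{[ae]})\circ d_a.\tag{6}$$

For a configuration $x=(q,S,\mathbf p)$ put

$$t_x=|S|_h\otimes\bigotimes_{p\in\mathbf p}g_p\;:\;|S_q|\to C_x.$$

We claim that $\varphi_x\circ t_x=g_q$. For kinds (a) and (b) this is immediate from the definitions.

For kind (c), compose the three groups of factors in (4) with $t_x$. Use naturality for $a\in S^-$, equation (6) for $a\in S^+$, and equation (2) for the blocks. Together with (1), this gives

$$\delta_x\circ t_x=T_q(t_{xe})\circ d_{S_q}.$$

Thus both $f_x=\varphi_x\circ t_x$ and $f_x=g_q$ satisfy

$$f_x=\beta_q\circ T_q(f_{xe})\circ d_{S_q}.$$

These are the equations (3) of a second small coalgebra on the graph of configurations. It has $\omega=m$ and the following two tracks.

- The first is $c[M,d]$, restricted to the raw occurrences. Its rank is at most $(k,n-1,0)$.
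- The second is $c$, restricted to the sets $S_q\setminus S$. The descendants of any one occurrence stay in a single block, and at an inner configuration that block is proper. So the rank is at most $(k-1,n,1)$.

Its structure maps are $d_{S_q}$ by (1). Condition (V) holds because a thread either stays raw, and then contains no top occurrence, or eventually lies in the second track. Lemma 5 proves the claim.

Taking $x=(q,S_q,\emptyset)$ in the claim gives $g_q=\psi_q\circ|S_q|_h$ for all $q$. Substituting this into (6) shows that $h$ satisfies (5). So $h$, and with it $g$, is the one constructed in §5.4. This completes the proof of Theorem 4. ∎

## 6. Circular proofs of linear logic

Let π be a circular proof of μMALL or μLL. Negate all formulas, so that sequents have the form $\Gamma\vdash$ and the valid threads are μ-threads. We turn a cover of π into a scheme with one track.

### 6.1 The hierarchy

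List the formulas of the root sequent and both cut formulas of every cut. Rename their bound variables apart as $X_1,\dots,X_n$, giving the smaller index to a binder that lies inside another. Let $B_i=\eta_iX_i.D_i$ be the subformula that binds $X_i$. Its free variables have indices greater than $i$.

The *skeleton* of a formula is obtained by replacing each maximal fixed-point subformula $B_j$ by $X_j$. Let $F_i$ be the skeleton of $D_i$, and let $H=(\eta_i,F_i)_i$.

Let $\sigma_i$ be the sequence of substitutions $[B_1/X_1],\dots,[B_i/X_i]$, applied in this order. The maximal fixed-point subformulas of $D_i$ have indices below $i$, and their free variables have indices at least $i$. Hence $F_i\sigma_{i-1}=D_i$. By induction, solving the first $i$ equations of $H$ gives $\sigma_i$. So the value of $H$ interprets the formulas $X_i\sigma_n$, with their usual unfoldings.

Label each root formula and cut formula by its skeleton, and propagate labels along the child relation. A side formula keeps its label. The label of a principal formula is decomposed or copied as the formula is, and unfolding replaces the label $X_i$ by $F_i$. An occurrence labelled $A$ is then an occurrence of the formula $A\sigma_n$.

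There are finitely many labels, so the labelled nodes reachable from the root form a cover $G$ of π. Let $A_a$ be the functor defined by the label of $a$. Put $\lambda(a)=i$ if $a$ is labelled $X_i$ and is being unfolded, and $\lambda(a)=0$ otherwise. The new occurrences are the cut formulas.

*Valid threads are good.* Let $i$ be the largest index that a thread unfolds infinitely often, and let $j$ be any such index. From a sufficiently late unfolding of $X_j$, the thread reaches $X_i$ while unfolding only variables of index below $i$. Passing to a subformula or unfolding creates no free variables, so $X_i$ is free in $X_j\sigma_{i-1}$. Thus $X_i\sigma_n$ is a subformula of $X_j\sigma_n$. It is therefore the smallest formula unfolded infinitely often, and validity says that $\eta_i=\mu$.

### 6.2 The rules

Take $K_v=\bot$. A rule without premises gives a leaf, and $\ell_v$ is its denotation.

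Let $\Box:\mathcal C^E\to\mathcal C$ be a lax symmetric monoidal functor, and put $\Diamond=\Box^\perp$. Transposing

$$\Box Y\otimes\Box\big((Y\otimes Y')^\perp\big)\to\Box\big(Y\otimes(Y\otimes Y')^\perp\big)\to\Box(Y'^\perp)$$

gives a natural map $\Box Y\otimes\Diamond Y'\to\Diamond(Y\otimes Y')$. This is an associative action, as one sees by transposing the associativity law of $\Box$.

At a node with a principal occurrence we therefore obtain a modality: put $T_S=\Diamond$ if $S$ contains that occurrence, and $T_S=\Box$ otherwise. The rule sends $(f_e)$ to $\Diamond(f_e)$ followed by the map $\Diamond(\bot,\dots,\bot)\to\bot$ dual to the unit of $\Box$. The remaining data are as follows.

| Left rule | $\Box$ | $\Diamond$ | θ at a side occurrence | θ at the principal occurrence |
|---|---|---|---|---|
| ⊗, 1, unfolding | identity | identity | identity | identity |
| & | identity | identity | identity | projection |
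| dereliction, weakening, contraction | identity | identity | identity | the structural map of ! |
| ⊕ | & | ⊕ | diagonal | identity |
| ⅋ | ⊗ | ⅋ | $A\cong A\otimes1$ or $A\cong1\otimes A$ | identity |
| promotion | ! | ? | $!A\to{!!A}$ | identity |

At a cut on $A$, put $T_S=\otimes$ for all $S$, and treat side occurrences as for ⅋. The rule cuts $Y_1\otimes A\to\bot$ against $Y_2\otimes A^\perp\to\bot$.

All these maps are natural. In each case the equation of the scheme is the usual interpretation of the inference.

### 6.3 Proof of Theorems 1 and 2 for linear logic

We have a valid scheme on $G$ whose equations are the pullback of those of π. Its pullback to $G\times_\pi G$ is also valid. Theorem 4 and Lemma 3 prove Theorem 2(1).

In the provability preorder, a solution is a family of finitarily provable sequents. So the conclusion of π has a finitary proof. The converse implication is known [10, 12]. This proves Theorem 1.

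For Theorem 2(2), let $\mathcal S$ be the category whose objects are closed formulas and whose morphisms $A\to B$ are finitary proofs of $\vdash A^\perp,B$. Two proofs are identified when they have the same denotation in every model, under every interpretation of the atoms. Let $\mathfrak F$ consist of the functors defined by formulas, acting on proofs by the usual derived functoriality rule [2, 11].

All the structure of a model is given by finitary proofs. Each axiom of a model is an equation or, as with the uniqueness of algebra morphisms, an implication between equations. It holds in $\mathcal S$ because it holds in every model. So $\mathcal S$ is a model, and denotation is a structure-preserving functor from $\mathcal S$ to any model.

By part (1), π has a solution in $\mathcal S$. Choose a finitary proof representing its value at the root. In any model, the image of this solution is a solution, and hence is the unique one. ∎

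## 7. The intuitionistic calculus

The types of μLJ are built from variables and $1$ by ×, +, → and fixed points in positive variables, which need not be strictly positive. Its circular proofs use the rules of LJ, with explicit weakening and contraction, and unfoldings on both sides. A thread is valid if the smallest formula it unfolds infinitely often is a μ on the left or a ν on the right. Finitary proofs use iteration and coiteration. See [8] for the rules.

A *model* of μLJ is a cartesian closed category $\mathcal A$ with finite coproducts and a class $\mathfrak G$ of functors of mixed variance. The class contains the projections, the constants, ×, + and ⇒. It is closed under composition that respects variance, and under parametrised initial algebras and final coalgebras in covariant arguments.

We reduce to μLL by the standard self-dualisation $\mathcal C=\mathcal A\times\mathcal A^{\mathrm{op}}$ (see [15]). This category has finite products and is ∗-autonomous, with unit $(1,1)$ and

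$$(A,A')^\perp=(A',A),\qquad(A,A')\otimes(B,B')=\big(A\times B,\ (A\Rightarrow B')\times(B\Rightarrow A')\big).$$

The functor $LA=(A,1)$ is full, faithful, strong monoidal, and left adjoint to the first projection $U$. So $!=LU$ is a linear exponential comonad.

Let $\mathfrak F$ consist of the functors whose two components are in $\mathfrak G$. By Bekić's lemma, an initial algebra on a product category can be computed one component at a time. Here this means a parametrised final coalgebra in $\mathcal A$ for the second component, followed by an initial algebra for the first. Both exist and lie in $\mathfrak G$. Thus $\mathcal C$ is a model of μLL.

Use the call-by-value translation of types:

$$X^*={!X},\qquad1^*={!1},\qquad(\eta X.A)^*={!\,\eta X.A^*},$$

$$(A\times B)^*={!(A^*\otimes B^*)},\quad(A+B)^*={!(A^*\oplus B^*)},\quad(A\to B)^*={!(A^*\multimap B^*)}.$$

Positivity ensures that bound variables end up unnegated. The translation commutes with unfolding, since $(A[\eta X.A/X])^*=A^*[\eta X.A^*/X]$.

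Translate a sequent $\Gamma\Rightarrow A$ to $\Gamma^*\vdash A^*$. A left logical rule becomes its linear counterpart followed by dereliction. A right logical rule becomes its linear counterpart followed by promotion. Identity, cut and the structural rules are unchanged.

This turns a circular proof π into a pre-proof $\pi^*$ of μLL. No cuts are introduced, so every thread of π gives a thread of $\pi^*$ that unfolds the same binders. As in §6.1, validity in either system is decided by the outermost binder unfolded infinitely often. So $\pi^*$ is a circular proof.

By induction on types, $A^*$ denotes $L\circ[\![A]\!]\circ U$, with $U$ applied to each argument. For the fixed-point case, note that $LFU$ has constant second component. Its initial algebra is therefore $L(\mu F)$, and its final coalgebra is $L(\nu F)$.

The functor $U$ sends ⊗ to ×, ⊕ to +, and $LA\multimap LB$ to $A\Rightarrow B$. Hence, under the full embedding $L$, each translated rule denotes the operation of the original rule. Solutions of π in $\mathcal A$ thus correspond bijectively to solutions of $\pi^*$ in $\mathcal C$. This proves Theorem 2(1) for μLJ.

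Part (2) follows as in §6.3, using finitary μLJ proofs modulo equality in all models. ∎

## 8. Consequences and scope

**Denotations.** Every model interprets every circular proof. The denotation depends only on the regular tree that the proof unfolds to, because each presentation covers the graph of distinct subtrees and solutions pull back along covers.

In the relational model the rules preserve directed unions. So the union of the finite approximations of a proof, the interpretation used in [1, 12], is a solution. By uniqueness, the finitary proof of Theorem 2 has exactly this relational denotation.

**Parsimonious logic.** Read $!A$ as $\nu X.\,1\,\&\,(A\otimes X)$, and $?A$ dually. The weakening, absorption and conditional promotion rules of [1] are then derivable without cuts, and progressing !-threads become valid threads. Hence every regular progressing coderivation of [1] has a finitary counterpart in μMALL, whether or not it is finitely expandable.

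**Scope.** The theorems concern the propositional systems with the standard thread condition. They do not cover the more liberal bouncing-thread condition [4], and we give no bound on the size of the finitary proof. The construction introduces fixed-point formulas that do not occur in the given proof. There is thus no conflict with the counterexample of [6], where the available inductive definitions are fixed in advance.
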